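\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\KK}{\mathbb K}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\der}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Generic semisimplicity and convergence]{Degenerating Fuchsian systems, generic semisimplicity, and convergence of WDVV-potentials}
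\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that the isomonodromy equations attached to a Frobenius manifold, when linearized along a formal solution, have a regular singularity, however the poles of the underlying Fuchsian system collide. We then deduce that every \emph{generically} semisimple formal Frobenius manifold over $\C$, with flat unit and Euler field, is convergent. Nothing is assumed about the algebra at the origin, logarithmic poles are allowed, and the metric is not needed. In particular, the Gromov--Witten potentials of every smooth projective variety with generically semisimple big quantum cohomology converge near the large radius limit, in all genera. An example shows that the theorem fails if generic semisimplicity is replaced by generic regularity of the Euler multiplication.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

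The subject of this paper is the convergence of formal solutions $\Phi\in\C[\![t^1,\dots,t^n]\!]$ of the Witten--Dijkgraaf--Verlinde--Verlinde (WDVV) equations
\begin{equation}\label{wdvv}
\sum_{\gamma,\delta}\Phi_{\al\bt\gamma}\,\eta^{\gamma\delta}\,\Phi_{\delta\rho\sigma}=\sum_{\gamma,\delta}\Phi_{\sigma\bt\gamma}\,\eta^{\gamma\delta}\,\Phi_{\delta\rho\al},\qquad \Phi_{1\al\bt}=\eta_{\al\bt},
\end{equation}
which are quasi-homogeneous with respect to an affine vector field $E$:
\begin{equation}\label{hom}
E\Phi=(3-d)\Phi+\text{terms of degree}\leq2 .
\end{equation}
Here the indices on $\Phi$ denote derivatives, and $(\eta_{\al\bt})$ is a constant invertible matrix with inverse $(\eta^{\al\bt})$. Such a series defines a formal family of Frobenius algebras, called a formal Frobenius manifold \cite{Man99}. If it converges, it defines a germ of Frobenius manifold in the sense of B.\,Dubrovin \cite{Dub96}.

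The solutions supplied by enumerative geometry are a priori only formal. The Gromov--Witten potential of a smooth projective variety is expected to converge \cite[\S4.3]{KM94}. Dubrovin suggested that, in the semisimple case, this should follow from the differential equations of the theory \cite[\S4.2, Problem 1]{Dub98}.

G.\,Cotti proved that $\Phi$ converges if the algebra \emph{at the origin} is semisimple \cite[Th.\,5.1]{Cot21}. He extended this to flat $F$-manifolds which are semisimple at the origin and not ``strictly doubly resonant'' \cite{Cot21b}. His proofs solve a Riemann--Hilbert--Birkhoff problem whose data are read off at the origin. In Gromov--Witten theory, however, one usually knows semisimplicity only at the \emph{generic} point of a formal neighbourhood. At the large radius limit the product is the cup product. The small quantum cohomology may be nowhere semisimple while the big one is generically semisimple, as for $IG(2,6)$ \cite{GMS15}. Outside the Fano case, it is not even known in advance that the Novikov variables can be given nonzero values.

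The other convergence theorems use special features of the target. H.\,Iritani treated toric varieties, and varieties with convergent small quantum cohomology whose cohomology is generated by divisors \cite{Iri07}. A.\,Zinger obtained bounds for projective complete intersections \cite{Zin14}. Very recently, torus actions were used by C.\,Li, Z.\,Liu, T.\,Y.\,Yu and C.\,Zhang for the flag varieties $G/P$ \cite{LLYZ26}, and by T.\,Milanov \cite{Mil26} and Iritani \cite{Iri26} for GKM manifolds. For arbitrary targets, M.\,McLean proved bounds which are factorial in the degree \cite{McL26}. The theorem of T.\,Coates and Iritani on convergence in higher genus \cite{CI15} assumes both generic semisimplicity and convergence in genus zero.

\medskip
Our main result, Theorem \ref{main}, says that \emph{every generically semisimple formal solution of \eqref{wdvv} and \eqref{hom} converges}. It also covers flat $F$-manifolds, with no condition on resonances, and structures with logarithmic poles, such as quantum cohomology at the large radius limit. It thus contains the convergence theorems of \cite{Cot21,Cot21b}, and it settles the semisimple case of Dubrovin's problem. It also shows that the genus zero hypothesis of \cite{CI15} is automatic (Theorem \ref{gw}).

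The proof does not construct an analytic model. We restrict the formal structure to a generic line through the origin. There the Euler multiplication $U(s)$ solves a nonlinear ordinary differential equation, which is singular at $s=0$. By a principle of B.\,Malgrange \cite{Mal89}, $U(s)$ converges if the linearized equation has a regular singularity. The nonlinear equation expresses the isomonodromy of the second structure connection \cite{Dub96,Man99}, a Fuchsian system whose poles are the eigenvalues of $U(s)$. We embed the linearized equation in a de Rham cohomology group of the adjoint Fuchsian system. It remains to prove that a Gauss--Manin connection is regular.

This last step is a version, over the formal base $\C[\![s]\!]$, of the regularity theorem of P.\,Deligne and N.\,Katz \cite{Del70,Kat70}. One has to know that no irregular singularity appears on the components created when the colliding poles are separated by blowing up. Statements of this type are due to Deligne in the analytic setting. They were studied algebraically, and for formal connections, by Y.\,Andr\'e \cite{And07,And07b} and K.\,Kedlaya \cite{Ked10}. We give a direct proof of the case we need, by a maximum principle on a tree, in the spirit of the convexity arguments of \cite{Ked10}.

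It is natural to ask whether generic semisimplicity can be weakened in turn. The reduction to an ordinary differential equation only requires the Euler multiplication to be generically a \emph{regular} matrix. Theorem \ref{counter} shows that this does not suffice, by means of a divergent example in dimension five. The convergence conjecture for non-semisimple quantum cohomology is not addressed here. As Section \ref{secsharp} shows, it cannot follow from \eqref{wdvv} and \eqref{hom} alone.

\medskip
\noindent{\bf Structure of the paper.} Section \ref{sec2} collects facts on regular singularities and two convergence criteria. In Section \ref{sec3} we prove the regularity of the Gauss--Manin connection and apply it to the linearized isomonodromy equation. Section \ref{sec4} introduces the formal structures. Section \ref{sec5} contains the main theorem and the counterexample. Section \ref{sec6} gives the applications to cohomological field theories and Gromov--Witten theory.

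\section{Regular singularities and convergence of formal solutions}\label{sec2}

We put $R=\C[\![s]\!]$, $K=\C(\!(s)\!)$ and $\theta=s\frac{d}{ds}$, and we write $v$ for the order in $s$. The valuation of a matrix is the minimum of the valuations of its entries.

\subsection{Regular differential modules}

\begin{defn}
A \emph{differential module} is a $K$-vector space $M$, of any dimension, with an additive map $\nabla\colon M\to M$ such that $\nabla(fm)=(\theta f)m+f\nabla m$. It is \emph{regular} if each of its elements lies in a finitely generated $R$-submodule stable under $\nabla$.
\end{defn}

In finite dimension this is the usual notion: in some basis, the matrix of $\nabla$ has entries in $R$.

\begin{lem}\label{ext}
Submodules, quotients, extensions and increasing unions of regular modules are regular.
\end{lem}
\begin{proof}
The case of submodules holds because $R$ is noetherian. Quotients and unions are clear. Let $M'\subseteq M$, with $M'$ and $M/M'$ regular, and let $m_1\in M$. Choose $m_2,\dots,m_k$ so that the classes of $m_1,\dots,m_k$ span a stable $R$-submodule of $M/M'$. Then $\nabla m_i\in m_i'+\sum_jRm_j$ with $m_i'\in M'$. If $L'\subseteq M'$ is a finitely generated stable $R$-module containing all the $m_i'$, then $L'+\sum_jRm_j$ is stable.
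\end{proof}

We will use the formal classification theorem over an arbitrary field of constants.

\begin{thm}[Turrittin, Levelt {\cite{Lev75}}]\label{LT}
Let $k$ be a field of characteristic zero, and let $(V,\nabla)$ be a finite-dimensional differential module over $(k(\!(s)\!),\theta)$. There exist a finite extension $k'/k$, an integer $q\geq1$, and a basis of $V\otimes k'(\!(s^{1/q})\!)$ in which
\[
\nabla=\theta-\theta Q-B_0,\qquad Q=\bigoplus_a\varphi_a I,\qquad B_0=\bigoplus_a B_{0,a}.
\]
Here the $\varphi_a\in s^{-1/q}k'[s^{-1/q}]$ are pairwise distinct, the blocks $B_{0,a}$ have entries in $k'$, and no two eigenvalues of a block differ by a nonzero element of $\frac1q\Z$.\qed
\end{thm}

\subsection{Convergence in one variable}
The next statement is the analogue for systems of Malgrange's criterion \cite{Mal89}. We include the standard proof.

\begin{prop}\label{malg}
Let $Y=(Y_1,\dots,Y_N)$ and $F=F_1/F_2$, with $F_1\in\C\{s\}[Y]^N$ and $F_2\in\C[Y]$. Let $y\in R^N$ satisfy $F_2(y)\neq0$ and $\theta y=F(s,y)$. Put $J=\der_YF(s,y)$. If $(K^N,\theta-J)$ is regular, then $y$ converges.
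\end{prop}
\begin{proof}
Choose $T\in GL_N(K)$ such that $J_0:=T^{-1}(JT-\theta T)$ has entries in $R$. After multiplying $T$ by a power of $s$ and truncating at a high order, we may assume that its entries are polynomials. Put $h=v(F_2(y))$ and $h'=-v(T^{-1})\geq0$. Fix an integer $\ell>3h+h'$ so large that $J_0(0)-\ell$ has no positive integer eigenvalue. Choose $p\in\C[s]^N$ with $v(y-p)>\ell+h'$, and write $y=p+s^\ell Tw$. Then $w\in sR^N$ and $\theta w=f(s,w)$, where
\[
f(s,W)=s^{-\ell}T^{-1}\bigl(F(s,p+s^\ell TW)-\theta p\bigr)-(T^{-1}\theta T+\ell)W .
\]
Since $F_2(p+s^\ell TW)$ is $s^h$ times a unit of $\C\{s,W\}$, the entries of $f$ lie in $\C\{s,W\}[s^{-1}]$. We check that there is no pole.

The $Y$-derivatives of $F$ of order $j$, evaluated at $p$ or at $y$, have valuation at least $-(j+1)h$. Hence the terms of $f$ of degree $j\geq2$ in $W$ have valuation at least $(j-1)\ell-(j+1)h-h'\geq0$. The linear term differs from $J_0-\ell$ by a matrix of valuation at least $\ell-3h>0$. It follows that $f(s,0)=\theta w-(f(s,w)-f(s,0))\in sR^N$.

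So $f$ is holomorphic at the origin, $f(0,0)=0$, and the matrices $k-\der_Wf(0,0)$, $k\geq1$, have uniformly bounded inverses. This is a non-resonant Briot--Bouquet system. Its unique formal solution with $w(0)=0$ converges, by the classical majorant argument; see \cite[Ch.\,4]{IKSY91}.
\end{proof}

\subsection{Convergence along lines}
The following fact is also classical.

\begin{lem}\label{lines}
Let $f\in\C[\![x^1,\dots,x^n]\!]$. If $f(sx)\in\C\{s\}$ for all $x$ in a nonempty open subset of $\C^n$, then $f$ converges.
\end{lem}
\begin{proof}
Write $f=\sum f_k$, with $f_k$ homogeneous of degree $k$. By Baire's theorem, there are a constant $M\geq1$ and a closed ball, with centre $x_0$ and radius $\eps>0$, on which $|f_k|\leq M^{k+1}$ for all $k$. Now $f_k(x)$ is the coefficient of $\zeta^k$ in $f_k(x_0+\zeta x)$. By Cauchy's estimate, $|f_k(x)|\leq M^{k+1}$ for $|x|\leq\eps$. Hence $\sum f_k$ converges uniformly for $|x|\leq\eps/2M$.
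\end{proof}

\section{Degenerating Fuchsian systems}\label{sec3}

\subsection{The Gauss--Manin connection}
Let $u_1,\dots,u_n\in R$ be pairwise distinct. They may agree to high order at $s=0$. Put
\[
P=\prod_i(\la-u_i),\qquad \mc O=K[\la,P^{-1}],
\]
and extend $\theta$ to $K(\la)$ by $\theta\la=0$. Given $A_1,\dots,A_n\in M_N(K)$, set
\begin{equation}\label{AB}
A=\sum_i\frac{A_i}{\la-u_i},\quad B=-\sum_i\frac{(\theta u_i)A_i}{\la-u_i},\quad \nabla_\la=\der_\la-A,\quad\nabla_\theta=\theta-B .
\end{equation}
Until Section \ref{seclin} we assume that
\begin{enumerate}
\item[(H1)] $\nabla_\la$ and $\nabla_\theta$ commute;
\item[(H2)] the entries of $B$ lie in $R[\la,P^{-1}]$.
\end{enumerate}
The residues $A_i$ may have poles of any order at $s=0$. By (H1), $\nabla_\theta$ makes the $K$-vector space $\mc O^N/\nabla_\la\mc O^N$ into a differential module.

\begin{thm}\label{GM}
The differential module $\mc O^N/\nabla_\la\mc O^N$ is regular.
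\end{thm}

The proof occupies the next three subsections. Let $\mf D=K(\la)\theta\oplus K(\la)\der_\la$. For $\tau=f\theta+g\der_\la\in\mf D$, put $\nabla_\tau=f\nabla_\theta+g\nabla_\la=\tau-A_\tau$. By (H1), this is a flat connection on $K(\la)^N$.

\subsection{The Poincar\'e rank at a disc}
A \emph{disc} is a subset $\xi=c+s^mR$ of $R$, with $c\in R$ and $m\in\Z_{\geq0}$. Put $y=(\la-c)/s^m$. The Gauss valuation $v_\xi(\sum a_jy^j)=\min v(a_j)$ of $K(\la)$ depends only on $\xi$. Its completion is $\C(y)(\!(s)\!)$, and we write $O_\xi\subset K(\la)$ for its valuation ring. The derivations
\[
\theta_{c,m}=\theta+\bigl(\theta c+m(\la-c)\bigr)\der_\la,\qquad \der_y=s^m\der_\la
\]
act on $\C(y)(\!(s)\!)$ as $s\,\der/\der s$ and $\der/\der y$. They form a basis of the $O_\xi$-module $\mf D_\xi$ of those $\tau\in\mf D$ which do not lower $v_\xi$.

For $\tau\in\mf D_\xi$, let $T_k(\tau)$ be the matrix obtained by applying $\nabla_\tau^k$ to the standard basis, and define
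\[
r_\xi(\tau)=\max\Bigl(0,\ \limsup_{k\to\infty}\frac{-v_\xi(T_k(\tau))}{k}\Bigr).
\]
Clearly $r_\xi(\tau)\leq\max(0,-v_\xi(A_\tau))$. The Leibniz rule gives
\[
v_\xi(\nabla^k_\tau w)\geq v_\xi(w)+\min_{j\leq k}v_\xi(T_j(\tau))
\]
for every vector $w$. Hence $r_\xi(\tau)$ can be computed in any basis, even after extending scalars to $k'(\!(s^{1/q})\!)$ with $k'$ finite over $\C(y)$. Put $r(\xi)=\sup_{\tau\in\mf D_\xi}r_\xi(\tau)$.

\begin{lem}\label{local}
We have $r(\xi)=r_\xi(\theta_{c,m})$. If $r(\xi)=0$, there is an $O_\xi$-lattice $\Lambda_\xi\subset K(\la)^N$ stable under $\nabla_\tau$ for all $\tau\in\mf D_\xi$.
\end{lem}
\begin{proof}
Apply Theorem \ref{LT} to $\nabla_{\theta_{c,m}}$, with $k=\C(y)$. In this proof $\theta$ stands for $\theta_{c,m}$. In the resulting basis, write $\nabla_{\der_y}=\der_y-\der_yQ-G$. Flatness reads
\[
\theta G+[G,\theta Q+B_0]=\der_yB_0 .
\]
For $a\neq b$, the series $\theta\varphi_a-\theta\varphi_b$ has negative valuation. Comparing lowest order terms gives $G_{ab}=0$. If a diagonal block $G_{aa}$ had a leading term $Zs^{-j}$ with $j>0$, then $[Z,B_{0,a}]=jZ$. This is excluded by the condition on the eigenvalues. So $G$ has no pole.

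Let $p\geq0$ be the largest pole order of the $\varphi_a$. In the new basis, the matrix of $\nabla_\tau$ has valuation at least $-p$ for every $\tau\in\mf D_\xi$. Thus $r(\xi)\leq p$. If $p>0$, then on a block with $v(\varphi_a)=-p$ the operator $\nabla_{\theta_{c,m}}$ lowers valuations by exactly $p$. Hence $r(\xi)=r_\xi(\theta_{c,m})=p$ in all cases.

If $p=0$, the $k'[\![s^{1/q}]\!]$-span of the new basis is stable under $\mf D_\xi$. Its intersection with $K(\la)^N$ lies between $s^jO_\xi^N$ and $s^{-j}O_\xi^N$ for some $j$, and is the required lattice.
\end{proof}

\subsection{A maximum principle}
Let $\mc T$ be the tree whose vertices are the discs $u_i+s^mR$, with $1\leq i\leq n$ and $m\geq0$. Its root is the disc $R$. The neighbours of a vertex $c+s^mR$ with $m\geq1$ are its parent $c+s^{m-1}R$ and its children, namely the discs $u_j+s^{m+1}R$ which it contains.

\begin{lem}\label{mean}
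Let $\xi\in\mc T$ be different from the root, with neighbours $\xi_1,\dots,\xi_d$. For every matrix $T$ with entries in $\mc O$ we have $d\,v_\xi(T)\geq\sum_jv_{\xi_j}(T)$.
\end{lem}
\begin{proof}
By choosing an entry of minimal valuation at $\xi$, we reduce to a nonzero $f\in\mc O$. Factor $f$ over an algebraic closure $\overline K$ of $K$. It is enough to prove the inequality for $\la-w$, $w\in\overline K$, with equality when $w$ is one of the $u_i$.

Write $\xi=c+s^mR$ and $t=v(c-w)$, so that $v_\xi(\la-w)=\min(m,t)$. If $t<m$, the valuation of $\la-w$ is $t$ at $\xi$ and at its children, and $\min(m-1,t)$ at the parent. If $t\geq m$, it is $m$ at $\xi$ and $m-1$ at the parent. It is then $m$ at all children, with at most one exception, where it is at most $m+1$. The inequality follows in both cases. If $w=u_i$, then either $t\leq m-1$, or $w$ lies in exactly one child. In both cases equality holds.
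\end{proof}

\begin{prop}\label{purity}
We have $r(\xi)=0$ for every $\xi\in\mc T$.
\end{prop}
\begin{proof}
{\bf Step 1: the root.} Since $P$ is monic, it has valuation zero at the root. By (H2) and Lemma \ref{local}, $r(R)=r_R(\theta)=0$.

\smallskip
\noindent{\bf Step 2: the mean value inequality.} Let $\xi=c+s^mR\in\mc T$, with $m\geq1$, and let $\tau=\theta_{c,m}$. Then $\tau\in\mf D_{\xi_j}$ for each neighbour $\xi_j$. For the parent, this follows from $\tau-\theta_{c,m-1}=(\la-c)\der_\la$. For a child $c'+s^{m+1}R$ we have
\[
\tau-\theta_{c',m+1}=\bigl((\theta-m)(c-c')-(\la-c')\bigr)\der_\la ,
\]
and $(\theta-m)(c-c')\in s^{m+1}R$ because $c-c'\in s^mR$.

The coefficients of $\tau$ are polynomials in $\la$, so each $T_k(\tau)$ has entries in $\mc O$. Lemmas \ref{local} and \ref{mean} give
\begin{equation}\label{subh}
r(\xi)=r_\xi(\tau)\leq\frac1d\sum_jr_{\xi_j}(\tau)\leq\frac1d\sum_jr(\xi_j).
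\end{equation}

\smallskip
\noindent{\bf Step 3: the ends of the tree.} Fix an integer $m_0\geq1$ larger than all $v(u_i-u_j)$, $i\neq j$. For $m\geq m_0$, the vertex $\xi=u_i+s^mR$ has exactly two neighbours. For $\tau=\theta_{u_i,m}$ we have
\[
A_\tau=\sum_{j\neq i}\frac{\theta u_i-\theta u_j}{\la-u_j}A_j+m\sum_j\frac{\la-u_i}{\la-u_j}A_j ,
\]
so $v_\xi(A_\tau)\geq\min_jv(A_j)-m_0$. Thus the sequence $r(u_i+s^mR)$, $m\geq m_0$, is bounded. It is convex by \eqref{subh}, hence non-increasing.

\smallskip
It follows that $r$ attains its maximum on $\mc T$. By \eqref{subh}, if the maximum is attained at a vertex other than the root, it is also attained at the parent of that vertex. So it is attained at the root, where $r$ vanishes.
\end{proof}

\subsection{Proof of Theorem \ref{GM}}
We follow the method of \cite{KO68,Kat70}. Start from $\Pb^1_R$, and blow up the points where the sections $\la=u_i$ meet the special fibre. Repeat this, $m_0$ times in all, with the strict transforms of the sections. We obtain a regular scheme $\mf X$, projective over $R$, on which the sections $\la=u_i$ and $\la=\infty$ are disjoint. The components of the special fibre correspond to the vertices $\xi=c+s^mR$ of $\mc T$ with $m\leq m_0$. The local ring at the generic point of the component $\xi$ is $O_\xi$. Let $D$ be the union of the special fibre and of the $n+1$ sections. Then $\mf X^\circ:=\mf X\setminus D=\Spec\mc O$.

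Let $\Theta$ be the sheaf of those $\tau\in\mf D$ which preserve $\mc O_{\mf X}$ and the ideal of $D$. The scheme $\mf X$ is covered by open subsets of the following charts, where $y=(\la-c)/s^m$ for a suitable $c\in\{u_1,\dots,u_n\}$:
\begin{itemize}
\item $\Spec R[y]$, with $D=\{s=0\}$, where $\Theta$ has basis $\theta_{c,m},\ \der_y$;
\item $\Spec R[y]$, with $D=\{sy=0\}$, where $\Theta$ has basis $\theta_{c,m},\ y\der_y$;
\item $\Spec R[y,y']/(yy'-s)$, with $D=\{s=0\}$, where $\Theta$ has basis $\theta_{c,m},\ y\der_y$;
\item $\Spec R[\la^{-1}]$, with $D=\{s\la^{-1}=0\}$, where $\Theta$ has basis $\theta,\ \la\der_\la$.
\end{itemize}
Hence $\Theta$ is locally free of rank two. It is closed under brackets, and $\tau\mapsto\tau(s)/s$ maps it onto $\mc O_{\mf X}$. Let $\Omega^1$ be its dual and $\Omega^2=\wedge^2\Omega^1$. Then $\omega=\Omega^1/\mc O_{\mf X}\frac{ds}s$ is invertible, and $\Omega^2=\frac{ds}s\wedge\omega$.

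By Lemma \ref{local} and Proposition \ref{purity}, we can fix a stable lattice $\Lambda_\xi$ for each component $\xi$. For $k\geq0$, let $\mc E_k$ be the coherent sheaf of those vectors in $K(\la)^N$ which
\begin{itemize}
\item lie in $s^{-k}\Lambda_\xi$ along each component $\xi$,
\item have poles of order at most $k$ along the $n+1$ sections,
\item have no pole along the other prime divisors.
\end{itemize}
This sheaf is stable under $\nabla_\tau$ for $\tau\in\Theta$, as we check one prime divisor at a time. Along the component $\xi$, the stalk of $\Theta$ is $\mf D_\xi$. Along $\la=u_i$, it is generated by $\theta+(\theta u_i)\der_\la$ and $(\la-u_i)\der_\la$. Along $\la=\infty$, it is generated by $\theta$ and $\la\der_\la$. By \eqref{AB}, the matrices $A_\tau$ of these generators have no pole along the respective section. Along the remaining divisors, $A$ and $B$ have no pole.

We therefore have de Rham complexes
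\[
\mc C_{\rm tot}=[\mc E_k\to\mc E_k\otimes\Omega^1\to\mc E_k\otimes\Omega^2],\qquad\mc C=[\mc E_k\to\mc E_k\otimes\omega],
\]
and an exact sequence $0\to\frac{ds}s\wedge\mc C[-1]\to\mc C_{\rm tot}\to\mc C\to0$. Its connecting homomorphism is an additive endomorphism of $\mathbb H^1(\mf X,\mc C)$, and it commutes with restriction to $\mf X^\circ$. On the affine scheme $\mf X^\circ$ we have $\mathbb H^1(\mf X^\circ,\mc C)=(\mc O^N/\nabla_\la\mc O^N)\,d\la$, and the connecting homomorphism is $\nabla_\theta$.

The complex $\mc C$ has coherent terms and an $R$-linear differential, and $\mf X$ is projective over $R$. So $\mathbb H^1(\mf X,\mc C)$ is a finitely generated $R$-module. Its image $L_k$ in $\mc O^N/\nabla_\la\mc O^N$ is thus finitely generated and stable under $\nabla_\theta$. Finally, for any $W\in\mc O^N$, the form $W\,d\la$ is a global section of $\mc E_k\otimes\omega$ when $k$ is large. The class of $W$ then lies in $L_k$.\qed

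\subsection{The linearized isomonodromy equation}\label{seclin}
We begin with a standard computation of the derivatives of eigenvalues.

\begin{lem}\label{eig}
Let $\delta$ be a derivation of a field, and let $\pi_1,\dots,\pi_n$ be pairwise orthogonal idempotent $n\times n$ matrices of rank one over this field. Suppose that $U=\sum u_i\pi_i$ and $C=\sum c_i\pi_i$ satisfy $\delta U=C+[\nu,C]$ for some matrix $\nu$. Then $\delta u_i=c_i$.
\end{lem}
\begin{proof}
The identity $\delta\pi_j=\pi_j\,\delta\pi_j+(\delta\pi_j)\pi_j$ implies $\tr(\pi_i\,\delta\pi_j)=0$ for all $i,j$. Hence $\delta u_i=\tr(\pi_i\,\delta U)=c_i+\tr(\nu[C,\pi_i])=c_i$.
\end{proof}

\begin{thm}\label{ode}
Let $\nu\in M_n(\C)$, $e\in\C^n$ and $a\in\C\{s\}^n$. Let $U,C\in M_n(R)$ satisfy
\begin{equation}\label{sys}
[U,C]=0,\qquad\theta U=C+[\nu,C],\qquad Ce=a .
\end{equation}
Assume that $U$ has $n$ distinct eigenvalues in $\overline K$, and that $e,Ue,\dots,U^{n-1}e$ is a basis of $K^n$. Then $U$ and $C$ converge.
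\end{thm}

\begin{proof}
The substitution $s\mapsto s^q$ preserves the hypotheses, provided we multiply $C$ and $a$ by $q$. The eigenvalues $u_i$ of $U$ are integral over $R$, so by Puiseux's theorem we may assume that $u_i\in R$. Let $\pi_i\in M_n(K)$ be the spectral projectors. By Lemma \ref{eig}, $C=\sum(\theta u_i)\pi_i$. Adding a scalar to $\nu$ does not change \eqref{sys}. So we may also assume that
\[
\nu\text{ is invertible},\qquad b_i:=\tr(\pi_i\nu)\notin\Z\quad\text{for all }i .
\]

\smallskip
\noindent{\bf Step 1: the equation for $U$.} For a matrix $Y$ with cyclic vector $e$, put
\[
c(s,Y)=\sum_{k=0}^{n-1}p_kY^k,\qquad(p_0,\dots,p_{n-1})^T=(e\,|\,Ye\,|\cdots|\,Y^{n-1}e)^{-1}a(s).
\]
This is the only matrix which commutes with $Y$ and sends $e$ to $a$. (Cyclic vectors are used in the same way in the reconstruction theorems of \cite{HM04,Iri07}.) Hence $C=c(s,U)$, and $U$ solves
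\[
\theta U=F(s,U),\qquad F=c+[\nu,c].
\]
This equation has the form considered in Proposition \ref{malg}.

For $\dot U\in M_n(K)$, define $\dot C$ by $c(s,U+\eps\dot U)=C+\eps\dot C$, where $\eps^2=0$. Note that $\dot Ce=0$. The linearized equation is the differential module
\[
\mc V=M_n(K),\qquad \mc D\dot U=\theta\dot U-\dot C-[\nu,\dot C].
\]
We will show that $\mc V$ is regular. Then $U$ converges by Proposition \ref{malg}. The matrix $C=c(s,U)$ is then a meromorphic germ without pole, so it converges too.

\smallskip
\noindent{\bf Step 2: the Fuchsian system.} Put $\rho=(\la-U)^{-1}$, $A=\rho\nu$ and $B=-C\rho\nu$. These matrices have the form \eqref{AB}, with $A_i=\pi_i\nu$, and they satisfy (H2). We have $\theta A=\rho(\theta U)\rho\nu$ and $\der_\la B=C\rho^2\nu$. Using only $[U,C]=0$, we also find $[A,B]=-\rho[\nu,C]\rho\nu$. Therefore
\begin{equation}\label{curv}
\theta A-\der_\la B+[A,B]=\rho\,(\theta U-C-[\nu,C])\,\rho\nu .
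\end{equation}
The right-hand side vanishes by \eqref{sys}, which gives (H1).

From now on we work with the adjoint system on $\mc M=M_n(\mc O)$, and we write
\[
\nabla_\la=\der_\la-\ad A,\qquad\nabla_\theta=\theta-\ad B .
\]
It also satisfies (H1) and (H2). By Theorem \ref{GM}, the module $\mc M/\nabla_\la\mc M$ is regular.

\smallskip
\noindent{\bf Step 3: a normalization at infinity.} Let $\mc M_j\subset\mc M$ be the space of matrices which are $O(\la^j)$ at $\la=\infty$. Put
\[
\mc G=\{G=G_1\la^{-1}+O(\la^{-2})\in\mc M_{-1}:\ G_1\nu^{-1}e=0\}.
\]
Since $B=O(\la^{-1})$, the operator $\nabla_\theta$ preserves each $\mc M_j$ and acts as $\theta$ on leading coefficients. So it preserves $\mc G$. Moreover, each of the modules $\mc M_{-1}/\mc G$ and $\mc M_j/\mc M_{j-1}$ embeds in a power of $(K,\theta)$. By Lemma \ref{ext}, $\mc M/\mc G$ is regular.

Since $A=O(\la^{-1})$, we have $\nabla_\la\mc G\subseteq\mc M_{-2}$. Consider the differential module
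\[
\mc H=\mc M_{-2}/\nabla_\la\mc G .
\]
The kernel of the natural map $\mc H\to\mc M/\nabla_\la\mc M$ is the image under $\nabla_\la$ of the submodule $\{G\in\mc M:\nabla_\la G\in\mc M_{-2}\}/\mc G$ of $\mc M/\mc G$. By Lemma \ref{ext} again, $\mc H$ is regular.

\smallskip
\noindent{\bf Step 4: a morphism $\mc V\to\mc H$.} The first order variations of $A$ and $B$ are
\[
\dot A=\rho\dot U\rho\nu\in\mc M_{-2},\qquad\dot B=-\dot C\rho\nu-C\rho\dot U\rho\nu=-\dot C\nu\la^{-1}+O(\la^{-2}).
\]
We have $\dot B\in\mc G$, because $\dot Ce=0$. The identity \eqref{curv} holds for the commuting pair $(U+\eps\dot U,C+\eps\dot C)$. Its coefficient of $\eps$ reads
\[
\nabla_\theta\dot A-\nabla_\la\dot B=\rho\,(\mc D\dot U)\,\rho\nu .
\]
Thus the $K$-linear map $\iota\colon\mc V\to\mc H$, which sends $\dot U$ to the class of $\dot A$, is a morphism of differential modules.

\smallskip
\noindent{\bf Step 5: injectivity.} Suppose that $\dot A=\nabla_\la G$ with $G\in\mc G$. At $\la=u_i$, the matrix $\dot A$ has a pole of order at most two. The coefficient of $(\la-u_i)^{-2}$ is
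\[
\pi_i\dot U\pi_i\nu=x_iA_i,\qquad x_i:=\tr(\pi_i\dot U).
\]
The matrix $A_i$ has rank one and trace $b_i\notin\Z$. The eigenvalues of $\ad A_i$ belong to $\{0,\pm b_i\}$, so $k+\ad A_i$ is invertible for every integer $k\geq1$.

If $G$ has a pole of order $k\geq1$ at $u_i$, with leading coefficient $g$, then $\nabla_\la G$ has a pole of order $k+1$, with leading coefficient $-(k+\ad A_i)g$. So $G$ has at most a simple pole at $u_i$. Its residue $g_i$ satisfies $-(1+\ad A_i)g_i=x_iA_i$, whence $g_i=-x_iA_i$. As $G$ vanishes at infinity,
\[
G=-\sum_i\frac{x_i\pi_i\nu}{\la-u_i},\qquad 0=G_1\nu^{-1}e=-\sum_ix_i\pi_ie .
\]
The vectors $\pi_ie$ are linearly independent, because $e$ is cyclic. Hence all the $x_i$ vanish, $G=0$, and $\rho\dot U\rho\nu=0$. This forces $\dot U=0$.

So $\mc V$ is isomorphic to a submodule of $\mc H$, and it is regular.
\end{proof}

\section{Formal Frobenius manifolds and flat $F$-structures}\label{sec4}

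\subsection{Homogeneous flat $F$-structures}
Let $H$ be a complex vector space with basis $\Delta_1,\dots,\Delta_n$. Let $x=(x^1,\dots,x^n)$ be formal variables. Fix a subset $L\subseteq\{1,\dots,n\}$ of \emph{logarithmic directions}, and put
\[
\delta_\al=x^\al\frac{\der}{\der x^\al}\quad(\al\in L),\qquad\delta_\al=\frac{\der}{\der x^\al}\quad(\al\notin L).
\]

\begin{defn}\label{flatF}
A \emph{homogeneous formal flat $F$-structure} consists of a vector $e\in H$, an operator $\mu\in\End H$, and pairwise commuting elements $C_1,\dots,C_n,\mc U$ of $(\End H)[\![x]\!]$, such that
\begin{equation}\label{Feq}
C_\al e=\Delta_\al,\qquad\delta_\al C_\bt=\delta_\bt C_\al,\qquad\delta_\al\mc U=C_\al+[C_\al,\mu].
\end{equation}
It is \emph{convergent} if $\mc U$ and all the $C_\al$ converge.
\end{defn}

We do not require $\mu$ to be diagonalizable. Let $\KK$ be the fraction field of $\C[\![x]\!]$. An operator on $H\otimes\KK$ which commutes with all the $C_\al$ is determined by its value on $e$. Hence the $\KK$-span $\mc A$ of the $C_\al$ coincides with their commutant. It is a commutative algebra of dimension $n$, it contains $\mc U$, and $H\otimes\KK$ is a free $\mc A$-module generated by $e$.

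\begin{defn}
The structure is \emph{generically semisimple} if the $\KK$-algebra $\mc A$ is semisimple. Equivalently, the power series $\det\bigl(\tr(C_\al C_\bt)\bigr)_{\al,\bt}$ is not identically zero.
\end{defn}

Semisimplicity at the origin, which is the hypothesis of \cite{Cot21,Cot21b}, means that this series has a nonzero constant term.

\subsection{Frobenius manifolds and flat $F$-manifolds}\label{secfrob}
Let $\Phi$ solve \eqref{wdvv} and \eqref{hom}. Take $x=t$, $L=\emptyset$ and $e=\Delta_1$. Let $C_\al$ be the operator of multiplication by $\Delta_\al$ for the product
\[
\Delta_\al\circ\Delta_\bt=\sum_{\gamma,\delta}\Phi_{\al\bt\gamma}\eta^{\gamma\delta}\Delta_\delta .
\]
For $h=\sum h^\al\Delta_\al$, write $C_h=\sum h^\al C_\al$. Put $\mc U=C_E$, and let $W=\nabla E$ be the constant matrix $(\der_\bt E^\al)$. Then
\[
\der_\al\mc U=C_{W\Delta_\al}+E(C_\al).
\]
The Euler condition $\mf L_E(\circ)=\circ$ reads $E(C_\al)+C_{W\Delta_\al}=C_\al+[W,C_\al]$. It is therefore equivalent to
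\begin{equation}\label{euler}
\der_\al\mc U=C_\al+[W,C_\al].
\end{equation}
So \eqref{Feq} holds with $\mu=\frac{2-d}2-W$.

The metric plays no role in this computation. It applies equally to a homogeneous formal flat $F$-manifold \cite{Cot21b}. Such a structure is given by a vector potential $(F^1,\dots,F^n)$ whose second derivatives $\der_\al\der_\bt F^\gamma$ define an associative product, with a flat unit and an affine Euler field. In both cases, the potential converges if and only if the $C_\al$ do.

\section{Convergence of generically semisimple formal Frobenius manifolds}\label{sec5}

We can now state the main result.

\begin{thm}\label{main}
Every generically semisimple homogeneous formal flat $F$-structure, with or without logarithmic directions, is convergent. In particular:
\begin{enumerate}
\item the potential of a generically semisimple formal Frobenius manifold over $\C$, with flat unit and Euler field, converges in a neighbourhood of the origin;
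\item the same holds for the vector potential of a generically semisimple homogeneous formal flat $F$-manifold over $\C$.
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{main}}
We first show that $\mc U$ has simple spectrum at the generic point. We then restrict to lines.

\smallskip
\noindent{\bf Part I.} The derivations $\delta_\al$ extend to an algebraic closure $\overline\KK$ of $\KK$. The algebra $\mc A\otimes\overline\KK$ has a basis of orthogonal idempotents $\pi_1,\dots,\pi_n$, and they act on $H\otimes\overline\KK$ with rank one. Write
\[
\mc U=\sum_iu_i\pi_i,\qquad C_\al=\sum_ic_{\al i}\pi_i .
\]
The matrix $(c_{\al i})$ is invertible, because the $C_\al$ form a basis of $\mc A$. Lemma \ref{eig}, with $\nu=-\mu$, gives $\delta_\al u_i=c_{\al i}$. Hence the $u_i$ are pairwise distinct.

It follows that $1,\mc U,\dots,\mc U^{n-1}$ is a basis of $\mc A$, so $e$ is a cyclic vector for $\mc U$. Let $g\in\C[\![x]\!]$ be the product of $\det(e\,|\,\mc Ue\,|\cdots|\,\mc U^{n-1}e)$ and of the discriminant of the characteristic polynomial of $\mc U$. We have shown that $g\neq0$.

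\smallskip
\noindent{\bf Part II.} Let $\Omega\subseteq\C^n$ be the nonempty open set where the lowest homogeneous part of $g$ does not vanish. Fix $x\in\Omega$. Put $a^\al(s)=1$ for $\al\in L$, and $a^\al(s)=sx^\al$ for $\al\notin L$. For every power series $f$ we have
\[
\theta\bigl(f(sx)\bigr)=\sum_\al a^\al(s)\,(\delta_\al f)(sx).
\]
By \eqref{Feq}, the matrices
\[
U(s)=\mc U(sx),\qquad C(s)=\sum_\al a^\al(s)\,C_\al(sx)
\]
satisfy \eqref{sys}, with $\nu=-\mu$ and $a=\sum a^\al\Delta_\al$. Since $g(sx)\neq0$, all the hypotheses of Theorem \ref{ode} hold. So $U(s)$ converges.

The matrix $C_\al(sx)$ commutes with $U(s)$ and sends $e$ to $\Delta_\al$. By the formula in Step 1 of the proof of Theorem \ref{ode}, it is a rational function of $U(s)$. Having no pole, it converges as well. This holds for every $x\in\Omega$, so Lemma \ref{lines} shows that $\mc U$ and the $C_\al$ converge. Statements (1) and (2) follow from Section \ref{secfrob}.\qed

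\subsection{Sharpness of the hypotheses}\label{secsharp}
Two well-known families show that neither hypothesis can simply be dropped. Let $f$ be a divergent series in one variable.
\begin{itemize}
\item The solution $\frac12(t^1)^2t^2+f(t^2)$ of \eqref{wdvv} is semisimple at the origin if $f'''(0)\neq0$. So the Euler field is needed.
\item The solution $\frac12(t^1)^2t^4+t^1t^2t^3+f(t^2)$ has the Euler field $t^1\der_1-t^3\der_3-2t^4\der_4$. So homogeneity alone is not enough.
\end{itemize}

There is a natural intermediate condition. Call a structure \emph{generically regular} if the minimal polynomial of $\mc U$ over $\KK$ has degree $n$. By Part I above, generic semisimplicity implies this. Under this weaker condition $e$ is still cyclic for $\mc U$, and the restriction to a generic line is still governed by the equation $\theta U=F(s,U)$. Nevertheless, convergence can fail.

\begin{thm}\label{counter}
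There is a generically regular formal Frobenius manifold over $\C$, of dimension five, with flat unit and with an Euler field $E$ such that $\nabla E$ is diagonalizable, whose potential diverges.
\end{thm}

\begin{proof}
The source of divergence is Kovalevskaya's classical example, with the heat equation replaced by $\varphi_u=\varphi_{ggg}$. We construct a matrix with commuting partial derivatives, and obtain flat coordinates from a primitive vector, as in \cite{LM04,Sab07}. We work with formal series in $a,u,g-1,w,b$. The series
\[
\varphi(u,g)=\sum_{j\geq0}(-1)^j\frac{(3j)!}{j!}\,u^jg^{-3j-1}
\]
satisfies $\varphi_u=\varphi_{ggg}$. The series $\varphi_u$ diverges, and $\varphi_u(0,1)=-6$.

\smallskip
\noindent{\bf Step 1: a block of rank three.} Let $H_0$ have basis $\eps_1,\eps_2,\eps_3$, with $\eta(\eps_i,\eps_j)=\delta_{i+j,4}$. The vectors
\[
f_1=\eps_1,\qquad f_2=\eps_2-g\eps_1,\qquad f_3=\eps_3+g\eps_2-\tfrac12g^2\eps_1
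\]
have the same Gram matrix. They satisfy $\der_gf_1=0$, $\der_gf_2=-f_1$ and $\der_gf_3=f_2$. Let $\mc N=\mc N(g)$ be the self-adjoint operator $f_1\mapsto f_2\mapsto f_3\mapsto0$. Then $\mc N^2=\eta(f_3,\cdot)f_3$ and $\der_g(\mc N^2)=\mc N$. Define
\[
M_0=u+w\mc N^2+\int_0^g\gamma\,\mc N(\gamma)\,d\gamma,\qquad
\psi=\varphi f_1+\varphi_gf_2+\bigl((w+g)\varphi_u-\varphi_{gg}\bigr)f_3,
\]
and put $\zeta=\der_u\psi$. Direct differentiation, using $\varphi_u=\varphi_{ggg}$, gives
\[
\der_g\psi=(w+g)(\varphi_uf_2+\varphi_{ug}f_3)=(w+g)\mc N\zeta,\qquad\der_w\psi=\varphi_uf_3=\mc N^2\zeta .
\]
Therefore
\begin{equation}\label{dM0}
dM_0=du+(w+g)\mc N\,dg+\mc N^2dw,\qquad d\psi=(dM_0)\,\zeta .
\end{equation}

\smallskip
\noindent{\bf Step 2: the Frobenius structure.} Let $H=\C e\oplus H_0\oplus\C e^*$, where $e,e^*$ are isotropic, orthogonal to $H_0$, and $\eta(e,e^*)=1$. Define a self-adjoint operator $M=a+M'$ on $H$ by
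\[
M'e=\psi+be^*,\qquad M'h=M_0h+\eta(\psi,h)e^*\quad(h\in H_0),\qquad M'e^*=0 .
\]
Let $Y=\der_bM$. It sends $e$ to $e^*$ and kills $H_0\oplus\C e^*$. For a polynomial $Z$ in $\mc N$, define $\widehat Z$ by
\[
\widehat Ze=Z\zeta,\qquad\widehat Zh=Zh+\eta(Z\zeta,h)e^*,\qquad\widehat Ze^*=0 .
\]
By \eqref{dM0}, the derivatives of $M$ with respect to $a,u,g,w,b$ are $1$, $\widehat1$, $(w+g)\widehat{\mc N}$, $\widehat{\mc N^2}$, $Y$. They commute, because
\begin{equation}\label{prod}
\widehat Z_1\widehat Z_2=\widehat{Z_1Z_2}+\eta(Z_1Z_2\zeta,\zeta)\,Y,\qquad Y\widehat Z=\widehat ZY=Y^2=0 .
\end{equation}

At the origin $a=u=w=b=0$, $g=1$, the $f_1$-component of $\zeta$ is $-6$. So $\zeta,\mc N\zeta,\mc N^2\zeta$ is a basis of $H_0$ there. Hence the components of $Me=ae+\psi+be^*$, minus their values at the origin, form a system of formal coordinates $t^\al$. Here the basis $(\Delta_\al)$ is $(e,\eps_1,\eps_2,\eps_3,e^*)$.

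The operators $C_\al=\der M/\der t^\al$ are self-adjoint, commute, and satisfy $C_\al e=\Delta_\al$. It follows that $\eta(C_\al\Delta_\bt,\Delta_\gamma)$ is totally symmetric, and so is its derivative with respect to $t^\delta$. It therefore equals $\Phi_{\al\bt\gamma}$ for a formal solution $\Phi$ of \eqref{wdvv}, with unit $e$.

\smallskip
\noindent{\bf Step 3: homogeneity.} Put
\[
E=a\der_a+u\der_u+\tfrac13(g\der_g+w\der_w)-\tfrac73b\der_b,\qquad W=\operatorname{diag}\bigl(1,-\tfrac13,-\tfrac23,-1,-\tfrac73\bigr).
\]
The series $\varphi$ has $E$-weight $-\frac13$. The $\eps_i$-component of $\psi$ has weight $-\frac i3$, and the $(i,j)$-entry of $M_0$ has weight $1+\frac{j-i}3$. Together with the weights of $a$ and $b$, this gives $E(M)=M+[W,M]$.

Applying this identity to $e$ gives $E(Me)=WMe$. So $E$ is affine in the coordinates $t^\al$, with $\nabla E=W$, and $\mf L_E\eta=-\frac43\eta$. Differentiating $\mc U=E(M)=M+[W,M]$ gives \eqref{euler}. Thus $E$ is an Euler field.

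\smallskip
\noindent{\bf Step 4: generic regularity.} By \eqref{prod}, the map $Z\mapsto\widehat Z+\eta(Z\zeta,\zeta)Y$ is multiplicative, and its image annihilates $Y$. Hence
\[
\mc A\cong\KK[\mc N]/(\mc N^3)\times\KK[Y]/(Y^2).
\]
Put $Z=E(M_0)=u+\frac13g(w+g)\mc N+\frac13w\mc N^2$. The two components of $\mc U=a+\widehat Z-\frac73bY$ are
\[
a+Z\qquad\text{and}\qquad a-\bigl(\eta(Z\zeta,\zeta)+\tfrac73b\bigr)Y .
\]
The coefficient of $Y$ is nonzero, since $\eta(Z\zeta,\zeta)$ does not depend on $b$. So the minimal polynomial of $\mc U$ is $(\la-a-u)^3(\la-a)^2$.

\smallskip
\noindent{\bf Step 5: divergence.} Suppose that $\Phi$ converges. Then $M$ is a convergent function of $t$, and so are $a$, $b$ and $M_0\eps_1$. By \eqref{dM0}, the polynomial map $(u,g,w)\mapsto M_0\eps_1$ is a local biholomorphism at $(0,1,0)$. So $u,g,w$ are convergent functions of $t$. By the inverse function theorem, $\psi$ is then a convergent function of $(u,g,w)$. This contradicts $\der_w\psi=\varphi_uf_3$.
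\end{proof}

\section{Application to CohFT's and Gromov--Witten theory}\label{sec6}

\subsection{Cohomological field theories}
Let $(\Omega_{g,k})$ be a cohomological field theory over $\C$ with flat unit, which is homogeneous in genus zero. Its genus zero potential
\[
\Phi(t)=\sum_{k\geq3}\frac1{k!}\int_{\overline{\mc M}_{0,k}}\Omega_{0,k}(t\otimes\dots\otimes t)
\]
defines a formal Frobenius manifold with Euler field \cite{KM94,Man99}. Theorem \ref{main} and Cauchy's estimates give the following bound. It requires nothing of the algebra defined by $\Omega_{0,3}$ alone.

\begin{cor}
If this formal Frobenius manifold is generically semisimple, there is a constant $M$ such that
\[
\Bigl|\int_{\overline{\mc M}_{0,k}}\Omega_{0,k}(\Delta_{\al_1}\otimes\dots\otimes\Delta_{\al_k})\Bigr|\leq k!\,M^k
\]
for all $k\geq3$ and all $\al_1,\dots,\al_k$.\qed
\end{cor}

\subsection{Gromov--Witten theory}
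Let $X$ be a smooth complex projective variety with $H^{p,q}(X)=0$ for $p\neq q$. This is no restriction for our purposes, since it follows from generic semisimplicity of the even quantum cohomology \cite{HMT09}. Choose a homogeneous basis $\Delta_1=1,\Delta_2,\dots,\Delta_n$ of $H=H^\bullet(X;\C)$, such that the classes $\Delta_\al$ with $\al\in L:=\{2,\dots,r+1\}$ form a nef integral basis of $H^2(X;\C)$. For an effective curve class $\bt$, put $Q^\bt=\prod_{\al\in L}Q_\al^{\Delta_\al\cdot\bt}$ and $|\bt|=\sum_{\al\in L}\Delta_\al\cdot\bt$. The genus zero potential is
\[
F_0^X=\sum_{\bt,k}\frac{Q^\bt}{k!}\langle t,\dots,t\rangle_{0,k,\bt}\in\C[\![Q,t]\!].
\]
The big quantum cohomology of $X$ is \emph{generically semisimple} if it is a semisimple algebra over the fraction field of $\C[\![Q,t]\!]$. This condition is purely formal.

\begin{thm}\label{gw}
Assume that the big quantum cohomology of $X$ is generically semisimple.
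\begin{enumerate}
\item The potential $F_0^X$ converges near the large radius limit $Q=t=0$.
\item There are constants $M$ and $M_0,M_1,M_2,\dots$ such that, in every genus $g$, the descendant invariants satisfy
\[
\bigl|\langle\tau_{d_1}\Delta_{\al_1},\dots,\tau_{d_k}\Delta_{\al_k}\rangle_{g,k,\bt}\bigr|\leq M_g\,\frac{k!}{d_1!\cdots d_k!}\,M^{d_1+\dots+d_k+k+|\bt|}.
\]
\item If $X$ is Fano, then $F^X_0|_{Q=1}$ defines a holomorphic function on a neighbourhood of the whole subspace $H^2(X;\C)$ of $H$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) By the divisor axiom, the operators $C_\al$ of quantum multiplication are power series in
\[
x^\al=Q_\al e^{t^\al}\quad(\al\in L),\qquad x^\al=t^\al\quad(\al\notin L),
\]
and $\der/\der t^\al$ acts on such series as $\delta_\al$. The Euler field
\[
E=c_1(X)+\sum_\al\bigl(1-\tfrac12\deg\Delta_\al\bigr)t^\al\Delta_\al
\]
does not involve the $t^\al$ with $\al\in L$. So $\mc U=C_E$ is also a power series in $x$. By the computation of Section \ref{secfrob}, we obtain a structure as in Definition \ref{flatF}. It is generically semisimple, so it converges by Theorem \ref{main}.

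The terms of $F_0^X$ with $\bt=0$ form a cubic polynomial. The operator $(\sum_{\al\in L}\delta_\al)^3$ multiplies the terms of class $\bt\neq0$ by $|\bt|^3\geq1$. Hence the convergence of the third derivatives of $F_0^X$ implies that of $F^X_0$.

(2) Coates and Iritani proved that generic semisimplicity, together with the convergence in (1), implies the NF-convergence of the total descendant potential \cite[Th.\,1.1]{CI15}. This property is equivalent to the stated bounds; see \cite[Rem.\,1.2(5)]{Iri26}.

(3) Write $t=(t',t'')$, where $t'$ collects the coordinates on $H^2(X;\C)$. Since $X$ is Fano, the $C_\al$ are power series in $t''$ whose coefficients are polynomials in the $Q_\bt e^{t^\bt}$, $\bt\in L$. The same is then true of the nonzero series $\det(\tr(C_\al C_\bt))$. At $Q=1$, its expansion at any point $(t'_0,0)$ is therefore nonzero. Theorem \ref{main} applies to the formal Frobenius manifold centred at that point. So the expansion of $F_0^X|_{Q=1}$ in powers of $t''$ converges uniformly near each point of $H^2(X;\C)$.
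\end{proof}

The corresponding result of \cite[\S6]{Cot21} assumes that all correlators converge at some value $Q=q$, and that the small quantum cohomology is semisimple there. Neither assumption is needed in Theorem \ref{gw}. For $G/P$, the theorem shows that the convergence proved in \cite{LLYZ26} is a consequence of the formal semisimplicity proved in the same paper.

Generic semisimplicity is preserved by blowing up finitely many points, by a theorem of A.\,Bayer \cite{Bay04}. It holds for smooth projective toric varieties \cite{Iri07} and for all flag varieties \cite{LLYZ26}. We obtain the following consequence.

\begin{cor}
Let $Y$ be a smooth projective variety with generically semisimple big quantum cohomology, for instance a toric variety or a flag variety $G/P$. Let $X$ be the blow-up of $Y$ at any finite set of points. Then statements (1) and (2) of Theorem \ref{gw} hold for $X$.\qed
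\end{cor}

\end{document}
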